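\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\C{{\mathbb C}}
\def\TT{{\mathbb T}}
\def\CC{{\mathcal C}}
\def\DD{{\mathcal D}}
\def\G{{\mathcal G}}
\def\O{{\mathcal O}}
\def\PP{{\mathcal P}}
\def\UU{{\mathcal U}}
\def\WW{{\mathcal W}}
\def\a{\mathfrak a}
\def\dd{\mathfrak d}
\def\f{\mathfrak f}
\def\g{\mathfrak g}
\def\h{\mathfrak h}
\def\l{\mathfrak l}
\def\s{\mathfrak s}
\def\t{\mathfrak t}
\def\bb{{\mathbf b}}
\def\bh{{\mathbf h}}
\def\bn{{\mathbf n}}
\def\bB{{\mathbf B}}
\def\bH{{\mathbf H}}
\def\bN{{\mathbf N}}
\def\wB{{\widetilde B}}
\def\st{{\rm st}}
\def\Ad{\operatorname{Ad}}
\def\ad{\operatorname{ad}}
\def\vol{\operatorname{vol}}
\def\rank{\operatorname{rank}}
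\def\Span{\operatorname{span}}

\begin{document}

\title[Classification of cluster structures of minimal degree]
{Classification of cluster structures of minimal degree on simple complex Lie groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\G$ be a simply connected simple complex Lie group of rank at least two. Consider a cluster
structure of full rank whose upper cluster algebra is $\O(\G)$. The product of its stable variables
has degree at least $2\rho$, and we classify the structures for which the degree equals $2\rho$.
No Poisson structure is assumed: the classical Yang--Baxter equation follows from the cluster axioms.
Up to translations, and with structures having the same stable divisor identified, the classes
correspond to aperiodic Belavin--Drinfeld triples for $\g\oplus\g$, taken modulo an explicit involution.
This gives a converse to the conjecture of Gekhtman, Shapiro and Vainshtein. It also shows that their
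list is incomplete: triples that mix the two copies of $\g$ give new cluster structures, already on $SL_3$.
\end{abstract}

\subjclass[2020]{13F60, 53D17, 17B62}
\keywords{Cluster algebra, Poisson--Lie group, Belavin--Drinfeld triple}

\maketitle

\section{Introduction}

One algebraic variety can carry many cluster structures. A systematic source of this phenomenon was
found by Gekhtman, Shapiro and Vainshtein \cite{GSV}. They proposed that regular cluster structures on a
simple complex Lie group $\G$ admit a classification parallel to the Belavin--Drinfeld classification of
classical R-matrices \cite{BD}, with the structure of Berenstein, Fomin and Zelevinsky \cite{BFZ}
corresponding to the standard R-matrix.

Such a classification has two halves. The first one, stated as Conjecture~3.2 in \cite{GSV}, says that
Belavin--Drinfeld data produce cluster structures. It was later extended to pairs of Belavin--Drinfeld triples,
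one for the left and one for the right action of $\G$. For $SL_n$ it was established in the
Cremmer--Gervais case \cite{GSVcg}, for triples of minimal size \cite{Ei}, and then for all pairs satisfying a
condition called aperiodicity \cite{GSVple, GSVuni}. Other types were treated in \cite{ES, Si}, and the recent
paper \cite{Ap} covers all aperiodic pairs in all types. Each of these works starts from an R-matrix.
The second half should say that there are no other cluster structures. We are not aware of any
result in this direction.

The goal of this paper is to prove the second half under a numerical normalization, and to find the correct list.
Some normalization is unavoidable, since the variety $\G$ has an infinite-dimensional group of automorphisms,
and each of them transforms one cluster structure into another. Ours involves only the stable variables.
We show that their product always has degree at least $2\rho$ with respect to the Peter--Weyl filtration,
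and we call a cluster structure {\em minimal\/} if the degree equals $2\rho$. This condition makes no
reference to Poisson geometry. It holds for every structure that has the properties required in \cite{GSV} and
is compatible with the Sklyanin bracket in a nondegenerate way.

We prove that every minimal cluster structure comes from a solution of the classical Yang--Baxter
equation (CYBE). The relevant Lie algebra turns out to be $\g\oplus\g$, so the discrete datum is a
Belavin--Drinfeld triple on two copies of the Dynkin diagram. We determine which triples occur and when two
of them give the same answer. Triples that preserve each copy are the pairs studied before. The other ones
give cluster structures that are not predicted by the conjecture or by its extension to pairs.
Throughout, two structures are identified if their stable variables define the same divisor. They then have the
same compatible brackets and the same toric action. We do not decide whether they must be mutation equivalent.

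Several ideas are borrowed. The logarithmic volume form of a cluster variety and the description of mutations by
blow-ups are due to Gross, Hacking and Keel \cite{GHK}. The valuations in Section~\ref{SecR} are those of the
wonderful compactification \cite{DP}. The principle that log canonical singularities imply semistability
appears, for instance, in \cite{Ha}. The map in Section~\ref{SecMap} is the Poisson map of \cite{GSVuni}, adapted to
$\g\oplus\g$ and given a new proof, and the recovery of an exchange matrix from a bracket goes back to \cite{GSV1}.
For triples that preserve each copy, the existence statement of our theorem is the result of \cite{Ap}; our proof does not use it.

Section~\ref{SecPrel} describes compatible brackets in terms of the stable variables. The classification is stated in
Section~\ref{SecMain}. In Section~\ref{SecR} we derive CYBE from a minimal cluster structure, and in Section~\ref{SecC} we build
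a cluster structure from a triple. The proof is completed in Section~\ref{SecProof}. Section~\ref{SecEx} lists the eleven classes
on $SL_3$.

\section{Cluster structures and logarithmic polyvector fields}\label{SecPrel}

\subsection{}
Let $\G$ be a simply connected simple complex Lie group of rank $\ell\ge2$ and dimension $N$.
The ring $\O(\G)$ is factorial and its units are constants. Fix a nonzero bi-invariant algebraic volume
form $\vol_\G$, and let $\vol_\G^{-1}$ be the dual $N$-vector field.

We use the terminology of \cite[Section~2]{GSV}. A seed $\Sigma$ on $\G$ consists of an extended cluster
$(x_1,\dots,x_N)$ generating the field $\C(\G)$ and an integer $n\times N$ matrix $\wB$ with a
skew-symmetrizable principal part. The last $m=N-n$ variables are stable. If $b_k$ is the $k$th row of $\wB$,
the exchange relation reads $x_kx_k'=x^{[b_k]_+}+x^{[-b_k]_+}$. Put
\[
L_\Sigma=\C[x_1^{\pm1},\dots,x_n^{\pm1},x_{n+1},\dots,x_N].
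\]
A cluster structure $\CC$ on $\G$ is called {\em admissible\/} if $\rank\wB=n$ and
$\O(\G)=\bigcap_{\Sigma\in\CC}L_\Sigma$. These are assertions (i) and (ii) of \cite[Conjecture~3.2]{GSV}, without the count
of stable variables. By the Laurent phenomenon \cite{FZ}, all cluster variables are then regular. Hence
$L_\Sigma=\O(\G)[(x_1\cdots x_n)^{-1}]$ is the coordinate ring of an open subset of $\G$.

Denote by $F_\CC$ the product of the stable variables. Two admissible structures are {\em equivalent\/}
if the functions $F_\CC$ are proportional.

Let $\t(\CC)$ be the space of vector fields for which all variables of all extended clusters are eigenfunctions.
It is the Lie algebra of the global toric action, and it consists of the fields $\sum w_ix_i\partial_{x_i}$ with
$\wB w=0$; thus $\dim\t(\CC)=m$. Let $\PP(\CC)$ be the space of compatible Poisson brackets, that is, of brackets
such that $\{x_i,x_j\}=\omega_{ij}x_ix_j$ with $\omega_{ij}\in\C$ in every extended cluster. We need two facts from
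\cite[Theorem~1.4]{GSV1}. A bracket of this form in one extended cluster is compatible if its coefficient matrix
$\Omega=(\omega_{ij})$ satisfies $\wB\Omega=(D\;0)$ with $D$ diagonal. If $\wB$ has full rank, then there is such a bracket
with $D$ invertible.

We say that a bivector field $\pi$ and a space $\t'$ of vector fields {\em span\/} if the image of $\pi$ together with $\t'$ spans
the tangent space at a generic point. A bracket $\pi\in\PP(\CC)$ is {\em nondegenerate\/} if $\pi$ and $\t(\CC)$ span.
This is a Zariski open condition on $\pi$. It holds when $D$ is invertible, since in this case no nonzero vector
in the row space of $\wB$ is annihilated by $\Omega$.

\subsection{}
By a valuation we mean the order of vanishing $v$ along a prime divisor $E$ on a smooth variety birational to $\G$.
A rational $k$-vector field $P$ is {\em logarithmic\/} along $v$ if
\begin{equation}\label{log}
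v\bigl(P(df_1,\dots,df_k)\bigr)\ge v(f_1)+\dots+v(f_k)
\end{equation}
for all $f_i\in\O(\G)$, and hence for all rational $f_i$. Equivalently, at the generic point of $E$ the field $P$ lies in the
$k$th exterior power of the module of regular vector fields tangent to $E$.

The form $\vol_\CC=d\log x_1\wedge\dots\wedge d\log x_N$ changes only by a sign under mutations. Each $d\log x_i$ is a logarithmic form along any $E$,
so $\vol_\CC$ has at most a simple pole along any valuation. Call a valuation {\em critical\/} if $\vol_\CC$ has a pole along it.

\begin{proposition}\label{intrinsic}
Let $\CC$ be admissible.

{\rm(i)} The form $\vol_\CC$ is a constant multiple of $\vol_\G/F_\CC$. The set of critical valuations is countable.

{\rm(ii)} $\PP(\CC)$ and $\t(\CC)$ consist of all regular bivector fields and vector fields on $\G$, respectively,
that are logarithmic along all critical valuations. In particular, they depend only on the equivalence class of $\CC$.

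{\rm(iii)} Any exterior product of degree $N$ of elements of $\PP(\CC)$ and $\t(\CC)$ is a constant multiple of $F_\CC\vol_\G^{-1}$.
If $\pi\in\PP(\CC)$ has generic rank $2k$, and $\pi$ and $\t'\subset\t(\CC)$ span, then
\begin{equation}\label{pfaff}
\pi^k\wedge X_1\wedge\dots\wedge X_{N-2k}=cF_\CC\vol_\G^{-1}
\end{equation}
for some $X_i\in\t'$ and $c\ne0$.
\end{proposition}

\begin{proof}
The function $F_\CC\vol_\CC/\vol_\G$ is a unit in every $L_\Sigma$. Therefore it is a unit in $\O(\G)$, and so a constant.

Let $v$ be critical. Then the forms $d\log x_i$ are a basis of the logarithmic forms at the generic point of $E$, so the
dual fields $x_i\partial_{x_i}$ are logarithmic along $v$. Consequently, each subspace $\{v\ge a\}$ of the ring of Laurent
polynomials is stable under these fields and is spanned by monomials. Thus $v$ is determined by the integers $v(x_i)$, which
proves (i). It also follows that the elements of $\PP(\CC)$ and $\t(\CC)$ are logarithmic along $v$. They are regular on $\G$, since they
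preserve every $L_\Sigma$.

Conversely, let a regular field $P$ be logarithmic along all critical valuations. In any extended cluster, the
coefficients of $P$ in the frame $x_i\partial_{x_i}$ are Laurent polynomials. They have no poles along the toric boundary
divisors of the cluster torus, since all these divisors are critical. Hence the coefficients are constant, and (ii) follows.
Assertion (iii) is linear algebra in the same frame.
\end{proof}

\section{Belavin--Drinfeld triples and the main theorem}\label{SecMain}

\subsection{}
Fix opposite Borel subgroups $B_\pm=HN_\pm$ of $\G$, and let $\g$ and $\h$ be the Lie algebras of $\G$ and $H$.
Let $\Delta$ be the set of simple roots and $2\rho$ be the sum of the positive roots. For two weights we write $\mu\le\lambda$ if $\lambda-\mu$ is a
nonnegative rational combination of simple roots. By the Peter--Weyl theorem, $\O(\G)=\bigoplus\O_\lambda$, where $\O_\lambda$
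is the span of the matrix coefficients of the irreducible module with highest weight $\lambda$. A function has
{\em degree at most $\lambda$\/} if it lies in $\bigoplus_{\mu\le\lambda}\O_\mu$.

An admissible cluster structure $\CC$ is called {\em minimal\/} if $F_\CC$ has degree at most $2\rho$. By Theorem~\ref{toR}(i) below,
no smaller bound is possible. For example, the standard structure has two stable variables of degree $\omega_i$ for each
fundamental weight $\omega_i$, so it is minimal. The Cremmer--Gervais structure on $SL_3$ from \cite{GSV} is minimal as well: its stable variables
have degrees at most $2\omega_1$ and $2\omega_2$.

\subsection{}
The group $\DD=\G\times\G$ acts on $\G$ by $(g_1,g_2)\cdot U=g_1Ug_2^{-1}$. This action transforms minimal cluster structures into minimal ones.
Equip $\dd=\g\oplus\g$ with its Killing form $\langle\cdot,\cdot\rangle$, and regard the elements of $\dd$ as vector fields on $\G$.
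For a function $f$, define $\xi_f(U)\in\dd$ by $\langle\xi_f(U),z\rangle=\frac d{dt}\big|_{t=0}f(e^{tz}\cdot U)$. An element
$r\in\Lambda^2\dd$, viewed as a skew-symmetric operator on $\dd$, defines a bivector field $\pi_r$ with the bracket
\[
\{f_1,f_2\}_r=\langle r\xi_{f_1},\xi_{f_2}\rangle .
\]

We call $r$ an {\em R-matrix\/} if the tensor corresponding to $R=r+\frac12$ satisfies CYBE. In terms of the Schouten bracket this reads
$[r,r]=\chi$, where $\chi$ is a fixed nonzero multiple of the Cartan trivector of $\dd$. The Sklyanin brackets of \cite{GSV} correspond to
R-matrices of the form $r_1\oplus(-r_1)$.

We use boldface for the subgroups $\bB_\pm=B_\pm\times B_\pm$, $\bN_\pm$, $\bH$ of $\DD$ and for their Lie algebras, and we identify $\bh$ with $\bh^*$.
The components of $\xi\in\dd$ in $\bn_+$, $\bh$, $\bn_-$ are denoted $\xi_>$, $\xi_0$, $\xi_<$. The set of simple roots of $\dd$ is $\Pi=\Delta\sqcup\Delta$.
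Let $\iota$ interchange the two copies of $\g$; it acts on $\bh$ and on $\Pi$.

A {\em triple\/} $T=(\Gamma_1,\Gamma_2,\gamma)$ consists of two subsets of $\Pi$ and an isometry $\gamma:\Gamma_1\to\Gamma_2$ that has no periodic orbits.
Choose root vectors with $\langle e_\alpha,e_{-\alpha}\rangle=1$. Extend $\gamma$ to a nilpotent Lie algebra endomorphism of $\bn_+$ by $\gamma e_\alpha=e_{\gamma\alpha}$ for
$\alpha\in\Gamma_1$ and $\gamma e_\alpha=0$ for $\alpha\in\Pi\setminus\Gamma_1$. The same letter denotes the corresponding endomorphism of $\bN_+$, and $\gamma^*$ is the adjoint map on $\bn_-$. Put
\[
\h_T=\{z\in\bh:\ \alpha(z)=(\gamma\alpha)(z)\ \text{for all }\alpha\in\Gamma_1\},\qquad \dim\h_T=2\ell-|\Gamma_1|,
\]
and let $H_T\subset\bH$ be the corresponding subtorus. We need the Belavin--Drinfeld theorem \cite{BD} for a semisimple Lie algebra; see \cite{De} or \cite{EL} for this generality.

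\begin{proposition}\label{bdclass}
{\rm(i)} For each triple $T$ there is an operator $S$ on $\bh$ such that $S+S^*=1$ and $S(\alpha-\gamma\alpha)=\alpha$ for $\alpha\in\Gamma_1$.
It is unique up to an element of $\Lambda^2\h_T$ and can be chosen rational. The formula
\begin{equation}\label{RT}
R\xi=(1-\gamma)^{-1}\xi_>+S\xi_0-\gamma^*(1-\gamma^*)^{-1}\xi_<
\end{equation}
defines an R-matrix $r=R-\frac12$. The pairs $(R\xi,(R-1)\xi)$ form the subalgebra
\begin{equation}\label{lT}
\l=\{(X,Y)\in\dd\oplus\dd:\ Y_>=\gamma X_>,\ \ X_<=\gamma^*Y_<,\ \ X_0=S(X_0-Y_0)\}.
\end{equation}

{\rm(ii)} Every R-matrix is conjugate under $\DD$ to one of these.
\end{proposition}

The R-matrices \eqref{RT} form the {\em class\/} of $T$. Put $\alpha^*=-w_0\alpha$, where $w_0$ is the longest element of the Weyl group of $\dd$.
Let $T^\dagger$ be the triple whose isometry is $(\gamma\alpha)^*\mapsto\alpha^*$, $\alpha\in\Gamma_1$.

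\begin{lemma}\label{central}
Let $r$ belong to the class of $T$. The centralizer of $r$ in $\dd$ equals $\h_T$. If $r$ is conjugate to an element of the class of $T'$, then $T'=T$.
The R-matrix $-r$ is conjugate to an element of the class of $T^\dagger$.
\end{lemma}

\begin{proof}
Consider $\sum_i[rz_i,z^i]$, where $z_i$ and $z^i$ are dual bases of $\dd$. For $j>0$ and a positive root $\beta$, the difference $\gamma^j\beta-\beta$, when defined, is nonzero and has height zero, so it is not a root.
Hence the above sum equals the sum of all positive roots of $\dd$. This is a regular element of $\bh$ that does not depend on $T$ and $S$.
Therefore the centralizer of $r$ lies in $\bh$, and a conjugation between two R-matrices \eqref{RT} lies in $\bH$. The first two claims now follow from \eqref{RT}.
Passing from $r$ to $-r$ interchanges $X$ and $Y$ in \eqref{lT}. Conjugating by a suitable representative of $w_0$ we get the last claim.
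\end{proof}

\subsection{}
We call a triple {\em aperiodic\/} if the partially defined map $\iota\gamma$ on $\Pi$ has no periodic orbits. This property is preserved by $T\mapsto T^\dagger$.
A triple is {\em split\/} if $\gamma$ preserves each copy of $\Delta$, and {\em mixed\/} otherwise. Up to a translation, split triples
give the brackets attached in \cite{GSVple} to pairs of triples for $\g$, and for them our notion of aperiodicity agrees with the one used there.

\begin{theorem}\label{main}
Let $\G$ be a simply connected simple complex Lie group of rank $\ell\ge2$.

{\rm(i)} For every aperiodic triple $T$ there is a minimal cluster structure $\CC_T$ on $\G$ with $2\ell-|\Gamma_1|$ stable variables.
Its global toric action is generated by $H_T$. Its compatible brackets are exactly $\pi_{ar+s}$, where $r$ is a fixed R-matrix in the class of $T$, $a\in\C$ and $s\in\Lambda^2\h_T$.

{\rm(ii)} Every minimal cluster structure on $\G$ is equivalent to $g\cdot\CC_T$ for some aperiodic triple $T$ and some $g\in\G\times\G$.

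{\rm(iii)} The structure $\CC_T$ is equivalent to a translate of $\CC_{T'}$ if and only if $T'=T$ or $T'=T^\dagger$.
\end{theorem}

In particular, there are only finitely many minimal cluster structures up to equivalence and translations. Each of them has at most $2\ell$ stable variables,
and only the standard one attains this bound.

\section{From cluster structures to R-matrices}\label{SecR}

This section is devoted to the proof of the following statement.

\begin{theorem}\label{toR}
Let $\CC$ be an admissible cluster structure on $\G$.

{\rm(i)} If $F_\CC$ has degree at most $\lambda$, then $\lambda\ge2\rho$.

{\rm(ii)} If some $\pi_r\in\PP(\CC)$ and $\t(\CC)\cap\dd$ span, then $\CC$ is minimal.

{\rm(iii)} If $\CC$ is minimal, then $\t(\CC)\subset\dd$, and every compatible bracket equals $\pi_r$ for a unique $r\in\Lambda^2\dd$. This $r$ commutes with $\t(\CC)$.

{\rm(iv)} If $\CC$ is minimal and $\pi_r\in\PP(\CC)$ is nondegenerate, then $r$ is a nonzero multiple of an R-matrix.
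\end{theorem}

\subsection{Valuations at infinity}
Let $\zeta$ be a primitive regular dominant cocharacter of $H$. On the big cell write a nonzero $f\in\O(\G)$ as
$f(u_-hu_+)=\sum_\mu f_\mu(u_-,u_+)h^\mu$, and put
\[
\deg_\zeta f=\max\{\mu(\zeta):\ f_\mu\ne0\}.
\]
Then $v_\zeta=-\deg_\zeta$ is the valuation of a boundary divisor of $N_-\times\overline H\times N_+$, where $\overline H$ is a toric partial compactification of $H$.
If $f\in\O_\lambda$, then only weights $\mu\le\lambda$ occur. Moreover, $f_\lambda\ne0$, because the operators $u_-pu_+$, where $p$ is the projection onto the highest weight line,
span all endomorphisms of the irreducible module. It follows that $\deg_\zeta f$ is the maximum of $\lambda(\zeta)$ over the nonzero Peter--Weyl components of $f$.
In particular, $v_\zeta$ is $\DD$-invariant.

Let $\WW_k$ be the $\DD$-module of regular $k$-vector fields on $\G$ that are logarithmic along all $v_\zeta$. The elements of $\dd$ preserve each $\O_\lambda$,
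so the image of $\Lambda^k\dd$ lies in $\WW_k$.

On the big cell, $\vol_\G$ is proportional to $h^{2\rho}\,du_-\wedge d\log h\wedge du_+$. By Proposition~\ref{intrinsic}(i), the order of the pole of $\vol_\CC$ along $v_\zeta$ equals
$1+2\rho(\zeta)-\deg_\zeta F_\CC$. This order is at most one, so $\deg_\zeta F_\CC\ge2\rho(\zeta)$ for all $\zeta$, which proves (i). The same formula shows that the following conditions are equivalent:
\begin{equation}\label{equiv}
\CC\text{ is minimal}\iff\text{all $v_\zeta$ are critical}\iff F_\CC\vol_\G^{-1}\in\WW_N.
\end{equation}
Together with \eqref{pfaff} this gives (ii).

If $\CC$ is minimal, then $\t(\CC)\subset\WW_1$ and $\PP(\CC)\subset\WW_2$ by \eqref{equiv} and Proposition~\ref{intrinsic}(ii).
The toric action preserves all compatible brackets. So (iii) is a consequence of the next lemma.

\begin{lemma}\label{W2}
The maps $\dd\to\WW_1$ and $\Lambda^2\dd\to\WW_2$ are isomorphisms.
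\end{lemma}

\begin{proof}
The three summands of $\Lambda^2\dd=(\Lambda^2\g\boxtimes1)\oplus(\g\boxtimes\g)\oplus(1\boxtimes\Lambda^2\g)$ have no common constituents, and each of them maps injectively.
The same holds for the two summands of $\dd$. It remains to prove surjectivity.

Let $V_1\boxtimes V_2$ be an irreducible submodule of $\WW_k$. Evaluation at the identity gives a nonzero $\G$-map $\phi:V_1\otimes V_2\to\Lambda^k\g$, which determines the submodule.
If $V_1$ or $V_2$ is trivial, then the fields are left or right invariant and come from $\Lambda^k\dd$. Assume that both are nontrivial.

{\it Step 1: a condition on weights}. Let $w_i\in V_i$ have weight $\mu_i$. Suppose that $\phi(w_1\otimes w_2)$ has a nonzero component in
$\g_{\beta_1}\wedge\dots\wedge\g_{\beta_k}$, where each $\beta_j$ is a root or zero. We claim that
\begin{equation}\label{zon}
\mu_1,\ \mu_2\in[0,\beta_1]+\dots+[0,\beta_k],
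\end{equation}
where the right hand side is a Minkowski sum of real segments.

Invariant frames on $N_-$, $H$ and $N_+$ form a basis of logarithmic vector fields along $v_\zeta$. At a point $h\in H$ this basis consists of the vectors $e_{-\beta}h$, $hz$ and $he_\beta$, where $\beta>0$ and $z$ runs over a basis of $\h$.
The value of the field $w_1\otimes w_2$ at $h$ is the left translate of $h^{-\mu_1}\phi(w_1\otimes w_2)$, and $he_{-\beta}=h^{-\beta}e_{-\beta}h$.
So the coefficient of our component is a nonzero multiple of $h^\nu$ with $\nu=-\mu_1+\sum_{\beta_j<0}\beta_j$. The field is logarithmic, hence $\nu(\zeta)\le0$, that is,
\[
\mu_1(\zeta)\ge\sum_j\min(0,\beta_j(\zeta)).
\]
Since $\phi$ commutes with the normalizer of $H$, this holds for all regular $\zeta$, and by continuity for all real $\zeta$. This is \eqref{zon} for $\mu_1$.
For $\mu_2$ it follows from $\mu_1+\mu_2=\sum\beta_j$.

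{\it Step 2: the extreme vector}. Let $w^+\in V_1$ be a highest vector, of weight $\lambda_1$, and $w^-\in V_2$ be a lowest vector, of weight $-\lambda_2$. Both $\lambda_i$ are dominant and nonzero.
The vector $w^+\otimes w^-$ generates $V_1\otimes V_2$, so $y=\phi(w^+\otimes w^-)\ne0$. By \eqref{zon}, each component of $y$ involves a positive root and a negative root.
This is impossible for $k=1$, and the first claim is proved. For $k=2$ we get that $y$ is a combination of terms $e_\beta\wedge e_{-\beta'}$ with $\beta,\beta'>0$.

Take a term that occurs in $y$. The element $\ad(e_{\beta'})y=\phi(w^+\otimes e_{\beta'}w^-)$ has a nonzero component in $\g_\beta\wedge\h$, hence $\lambda_1\in[0,\beta]$.
Similarly, applying $\ad(e_{-\beta})$ we get $\lambda_2\in[0,\beta']$. Thus $\beta$ and $\beta'$ are dominant roots determined by $\lambda_1$ and $\lambda_2$, and $y$ consists of a single term.

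Let $\theta$ be the highest root, and suppose that $\beta\ne\theta$. Then $\beta$ is the highest short root and $\alpha=\theta-\beta$ is a positive root.
The element $\ad(e_\alpha)y=\phi(w^+\otimes e_\alpha w^-)$ has a nonzero component in $\g_\theta\wedge\g_{-\beta'}$, so $\lambda_1\in[0,\theta]+[0,-\beta']$.
But $\beta'$ equals $\theta$ or $\beta$, and in neither case does this set contain a positive multiple of $\beta$. Hence $\beta=\theta$, and similarly $\beta'=\theta$.
Therefore $y$ is a multiple of $e_\theta\wedge e_{-\theta}$, and $\lambda_1=\lambda_2=a\theta$ with $0<a\le1$.

{\it Step 3}. The vector $e_\theta\otimes e_{-\theta}$ generates $\g\otimes\g$, so $\phi$ is onto $\Lambda^2\g$. The latter has a weight $2\theta-\alpha$ with $\alpha$ simple,
while all weights of $V_1\otimes V_2$ are $\le2a\theta$. Compare the coefficients of a simple root other than $\alpha$; it exists since $\ell\ge2$. We get $a=1$.
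So $V_1\simeq V_2\simeq\g$, and $\phi$ is proportional to the exterior product, since this is so on a generating vector. Thus our submodule is the image of $\g\boxtimes\g$.
\end{proof}

\subsection{The Yang--Baxter equation}
The Schouten bracket $[\pi_r,\pi_r]$ is, up to a sign, the image of $[r,r]\in\Lambda^3\dd$. The next lemma shows that $\pi_r$ is Poisson if and only if $[r,r]\in\C\chi$.

\begin{lemma}\label{W3}
The kernel of the map $\Lambda^3\dd\to\WW_3$ is $\C\chi$.
\end{lemma}

\begin{proof}
We have $\Lambda^3\dd=(\Lambda^3\g\boxtimes1)\oplus(\Lambda^2\g\boxtimes\g)\oplus(\g\boxtimes\Lambda^2\g)\oplus(1\boxtimes\Lambda^3\g)$, and each summand maps injectively.
Since $\g$ and $\Lambda^2\g$ have no invariants, an irreducible module common to two summands is either trivial or $\g\boxtimes\g$.

The invariants are spanned by the Cartan trivectors $\chi_1$, $\chi_2$ of the two copies of $\g$. At the identity they take opposite nonzero values, so they contribute to the kernel the line spanned by $\chi_1+\chi_2$, which is $\C\chi$.

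A copy of $\g\boxtimes\g$ in the kernel gives nonzero $\G$-maps $\delta_1,\delta_2:\g\to\Lambda^2\g$ such that $\delta_1(x)\wedge y=x\wedge\delta_2(y)$ for all $x,y\in\g$.
Then $\delta_1(x)\wedge x\wedge y=0$ for all $y$, and hence $\delta_1(x)\wedge x=0$, since $N>3$. Therefore $\delta_1(e_\theta)=e_\theta\wedge z$ with $z\in\h$.
This is a highest vector, so $\alpha(z)\,e_\theta\wedge e_\alpha=0$ for all simple $\alpha$. As $\theta$ is not simple, $z=0$ and $\delta_1=0$, a contradiction.
\end{proof}

To prove (iv) it remains to exclude the triangular case $[r,r]=0$. We do this by comparing the following two lemmas.

\begin{lemma}\label{semistable}
If $\CC$ is admissible, then the closure of the $\DD$-orbit of $F_\CC$ does not contain zero.
\end{lemma}

\begin{proof}
Otherwise, by the Hilbert--Mumford criterion, there is a one-parameter subgroup of $\DD$ for which all weight components of $F_\CC$ have positive weights.
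Write $\C(\G)=\mathbb K(s)$, where $\mathbb K$ is the field of invariants of this subgroup and $s$ is an eigenfunction of the smallest positive weight. Then $F_\CC\in s\mathbb K[s]$.
The form $\vol_\G$ is invariant, so it equals $\eta\wedge d\log s$, where $\eta$ is a top degree form of $\mathbb K$. Hence $\vol_\G/F_\CC$ has a pole of order at least two along $s=0$.
This contradicts Proposition~\ref{intrinsic}(i), since $\vol_\CC$ has at most simple poles.
\end{proof}

\begin{lemma}\label{unstable}
Let $r\in\Lambda^2\dd$ and $X_1,\dots,X_{N-2k}\in\dd$ satisfy
\begin{equation}\label{triang}
[r,r]=0,\qquad [X_i,r]=0,\qquad [X_i,X_j]=0.
\end{equation}
Then the closure of the $\DD$-orbit of $r^k\wedge X_1\wedge\dots\wedge X_{N-2k}\in\Lambda^N\dd$ contains zero.
\end{lemma}

\begin{proof}
Conditions \eqref{triang} are closed and invariant, and the closure of any orbit contains a closed orbit. So we may assume that the tuple $(r,X_1,\dots,X_{N-2k})$ has a closed orbit, and
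it suffices to show that in this case the product vanishes.

Since $[r,r]=0$, the image $\f$ of $r$ is a subalgebra, and the inverse of $r$ is a nondegenerate $2$-cocycle $\omega$ on $\f$. By \eqref{triang}, $\a=\f+\Span(X_i)$ is a subalgebra and $[\a,\a]\subset\f$.
Let $Q\subset\DD$ be the smallest algebraic subgroup whose Lie algebra contains $\a$. The derived algebra of this Lie algebra equals $[\a,\a]$.

The group $Q$ is reductive, by the following standard argument (compare \cite{Ri}). Otherwise, by \cite{BT}, $Q$ lies in a parabolic subgroup whose unipotent radical contains that of $Q$.
The projection of our tuple to a Levi subalgebra is a limit of its conjugates, and hence is conjugate to it. But the group attached to the projected tuple lies in the projection of $Q$, which has smaller dimension than $Q$.

Thus $\s=[\a,\a]$ is semisimple, and $\f$ is the direct sum of $\s$ and a central ideal. The cocycle identity shows that this ideal is $\omega$-orthogonal to $\s=[\s,\s]$.
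By Whitehead's lemma, $\omega(x,y)=\langle a,[x,y]\rangle$ on $\s$ for some $a\in\s$. Then $a$ lies in the kernel of $\omega$, so $a=0$, and hence $\s=0$.
Therefore $Q$ is a torus and $\dim\a\le2\ell<N$. The product lies in $\Lambda^N\a=0$.
\end{proof}

Now let $\CC$ be minimal and $\pi_r\in\PP(\CC)$ be nondegenerate. Choose $X_i\in\t(\CC)\subset\dd$ as in \eqref{pfaff}. They commute with each other and with $r$.
If $[r,r]=0$, then by Lemma~\ref{unstable} the closure of the orbit of $F_\CC$ contains zero, contrary to Lemma~\ref{semistable}.
So $[r,r]$ is a nonzero multiple of $\chi$ by Lemma~\ref{W3}, and a multiple of $r$ is an R-matrix. Theorem~\ref{toR} is proved.

\section{From triples to cluster structures}\label{SecC}

\subsection{A Poisson map}\label{SecMap}
Fix a triple $T$ and an R-matrix $r=R-\frac12$ in its class. Let $R_\st\xi=\xi_>+S\xi_0$ be the operator from the trivial class with the same $S$.
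Denote by $\pi_\st$ and $\{\cdot,\cdot\}_\st$ the corresponding bivector field and bracket. The pairs $(R_\st\xi,(R_\st-1)\xi)$ form the space
\[
\l_\st=\{(x,y)\in\bb_+\oplus\bb_-:\ x_0=S(x_0-y_0)\}.
\]

Put $\UU=B_+B_-\cap B_-B_+$. For $U\in\UU$ define $V=(V_1,V_2)\in\bN_+$ by $U\in V_1B_-$ and $U^{-1}\in V_2B_-$. Set
\[
A=\cdots\gamma^3(V)\gamma^2(V)\gamma(V),\qquad K=AV,\qquad \psi(U)=A\cdot U=A_1UA_2^{-1}.
\]
The product is finite, and $A=\gamma(K)$. The morphism $\psi:\UU\to\G$ commutes with the action of $H_T$.

We will use the orthogonal involution $\sigma(z_1,z_2)=(\Ad_Uz_2,\Ad_U^{-1}z_1)$ of $\dd$. Its fixed space is the Lie algebra of the stabilizer of $U$.
So $f\mapsto\xi_f$ identifies covectors at $U$ with the solutions of $\sigma\xi=-\xi$. Note that $\sigma(\bb_-)=\Ad_V\bb_-$ and $\sigma(\bn_-)=\Ad_V\bn_-$.

\begin{proposition}\label{poisson}
The map $\psi:(\UU,\pi_\st)\to(\G,\pi_r)$ is Poisson and dominant. If $T$ is aperiodic, then $\psi$ is an open embedding.
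\end{proposition}

\begin{proof}
Regard $\bN_+$ as the big cell of $\DD/\bB_-$. For a function $\varphi$ on $\bN_+$ define $\eta\in\Ad_V\bn_-$ by $\langle\eta,z\rangle=\frac d{dt}\big|_{t=0}\varphi(e^{tz}V\bB_-)$.
The flag $V\bB_-$ equals $(UB_-,U^{-1}B_-)$, hence $\xi_{\varphi\circ V}=\eta-\sigma\eta$. Here $\sigma\eta\in\bn_-$, and $R_\st-\frac12$ acts on $\bn_-$ as $-\frac12$.
Using $\sigma\xi_f=-\xi_f$, we get
\begin{equation}\label{flag}
\{\varphi\circ V,f\}_\st=\langle(R_\st-1)\eta,\xi_f\rangle,\qquad
\{\varphi_1\circ V,\varphi_2\circ V\}_\st=\langle R_\st\eta_1,\eta_2\rangle .
\end{equation}
The second formula follows from the first one, since $(R_\st-1)\eta_1\in\bb_-$ is orthogonal to $\sigma\eta_2$ and $\langle\eta_1,\eta_2\rangle=0$.

Let $f$ be a function on $\G$ and $\xi=\xi_f(\psi(U))$. Put
\[
(X,Y)=(\Ad_K^{-1}R\xi,\ \Ad_A^{-1}(R-1)\xi).
\]
The subalgebra $\l$ contains all pairs $(z,\gamma z)$ with $z\in\bn_+$, so it is stable under $(K,A)$. Hence $(X,Y)\in\l$.

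The differential of $f\circ\psi$ at $U$ is a sum of two terms. The first one is obtained by keeping $A$ fixed; it corresponds to
$\xi'=\Ad_A^{-1}\xi=\Ad_VX-Y$. The second one is the differential of $\varphi\circ V$, where $\varphi(V)=f(A(V)\cdot U)$ with $U$ fixed. Let us find $\eta$ for this $\varphi$.
For a variation $\delta V=Vz$, $z\in\bn_+$, put $\kappa=\delta K\,K^{-1}$. Then $\delta A\,A^{-1}=\gamma\kappa$ and $\kappa=\gamma\kappa+\Ad_Kz$. By \eqref{RT},
\[
\delta\varphi=\langle\xi,\gamma(1-\gamma)^{-1}\Ad_Kz\rangle=-\langle R\xi,\Ad_Kz\rangle=-\langle X_<,z\rangle .
\]
So $\eta=-\Ad_VX_<$, and
\[
\xi'+\eta=x-(Y_0+Y_<),\qquad\text{where}\quad x=\Ad_V(X_>+X_0)-Y_> .
\]
The pair $(x,Y_0+Y_<)$ lies in $\l_\st$, since $x\in\bb_+$ and $x_0=X_0$. Therefore $R_\st(\xi'+\eta)=x$.

Now take two functions $f_1$, $f_2$ and mark the corresponding objects by the indices $1$, $2$. By \eqref{flag} and $(R_\st-1)^*=-R_\st$,
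\[
\{f_1\circ\psi,f_2\circ\psi\}_\st+\tfrac12\langle\xi_1,\xi_2\rangle=\langle x_1-\eta_1,\xi_2'\rangle+\langle x_1,\eta_2\rangle .
\]
We have $x_1-\eta_1=\Ad_A^{-1}R\xi_1-Y_{1,>}$ and $\langle x_1,\eta_2\rangle=-\langle X_{1,>},X_{2,<}\rangle-\langle Y_{1,>},\eta_2\rangle$. Besides, $(\xi_2'+\eta_2)_<=-Y_{2,<}$. So the right hand side equals
\[
\langle R\xi_1,\xi_2\rangle-\langle X_{1,>},X_{2,<}\rangle+\langle Y_{1,>},Y_{2,<}\rangle .
\]
By \eqref{lT}, both of the last two pairings equal $\langle\gamma X_{1,>},Y_{2,<}\rangle$. They cancel, and $\psi$ is Poisson.

Since $\gamma$ has no periodic orbits, there is a cocharacter $z(t)$ of $\bH$ on which all $\gamma\alpha-\alpha$, $\alpha\in\Gamma_1$, take the same positive value $p$.
Conjugating $\psi$ by $z(t)$ amounts to replacing $\gamma e_\alpha$ by $t^p\gamma e_\alpha$ for $\alpha\in\Gamma_1$. As $t\to0$, the conjugated map tends to the inclusion $\UU\subset\G$. Hence $\psi$ is dominant.

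Finally, let $T$ be aperiodic. We show that $U$ is determined by $Z=\psi(U)$. By construction,
\[
K_1B_-=ZA_2B_-,\qquad K_2B_-=Z^{-1}A_1B_- .
\]
For $\alpha\in\Pi$, let $P_\alpha\supset\bB_-$ be the maximal parabolic subgroup of $\DD$ whose Levi factor has simple roots $\Pi\setminus\{\alpha\}$.
The above equations show that the coset $KP_{\iota\beta}$ is determined by $Z$ and $AP_\beta$. Recall that $A=\gamma(K)$. If $\beta\notin\Gamma_2$, then $AP_\beta=P_\beta$.
If $\beta=\gamma\alpha$, then $AP_\beta$ is determined by $KP_\alpha$, because $\gamma(\bN_+\cap P_\alpha)\subset P_\beta$.
As $\iota\gamma$ has no periodic orbits, induction along its orbits shows that all cosets $KP_\alpha$ are determined by $Z$. They determine $K$, then $A$, and then $U$.
An injective morphism between smooth complex varieties of the same dimension is an open embedding.
\end{proof}

\begin{proposition}\label{span}
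The bracket $\pi_r$ and the space $\h_T$ span if and only if $T$ is aperiodic.
\end{proposition}

\begin{proof}
The map $\psi$ is dominant, Poisson and $H_T$-equivariant, so we may replace $\pi_r$ by $\pi_\st$ on $\UU$. We look for nonzero covectors $\xi$ that lie in the kernel of $\pi_\st$ and annihilate $\h_T$.

Write $\xi=x-y$ with $(x,y)\in\l_\st$. The element $\xi$ is a covector in the kernel if and only if $\sigma(x-y)=y-x$ and $\sigma(x+y)=x+y$, that is, $y=\sigma x$.
Then $x\in\bb_+\cap\Ad_V\bb_-=\Ad_V\bh$. If $x=\Ad_V\mu$ with $\mu\in\bh$, then $x_0=\mu$ and $(\sigma x)_0=\iota\mu$, because $UV_2$ and $U^{-1}V_1$ lie in $B_-$.
So the kernel is identified with the space of solutions of $\mu=S(\mu-\iota\mu)$, and $\xi_0=\mu-\iota\mu$.

The covector annihilates $\h_T$ if and only if $\mu-\iota\mu=\nu-\gamma\nu$ for some $\nu\in\Span\Gamma_1$; here $\gamma$ is extended linearly.
Since $S(\nu-\gamma\nu)=\nu$, the two conditions together are equivalent to $\mu\in\Span\Gamma_1$ and $\iota\gamma\mu=\mu$.
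A nonzero solution exists exactly when $\iota\gamma$ has a periodic orbit.
\end{proof}

\subsection{Recovering the seed}
The next statement replaces the usual explicit verification of exchange relations.

\begin{proposition}\label{seed}
Let $\pi$ be a regular Poisson bracket on $\G$, and let $\TT\subset\G$ be an open $H_T$-stable subset isomorphic to $(\C^*)^N$. Assume that the coordinates on $\TT$ are log-canonical with rational coefficients, and that $\pi$ and $\h_T$ span.
Then there is an admissible cluster structure $\CC$ such that $\TT$ is the torus of one of its seeds, $\pi\in\PP(\CC)$ and $\h_T\subset\t(\CC)$.
\end{proposition}

\begin{proof}
Since $\TT$ is affine, its complement is a union of prime divisors $E_i=\{x_i=0\}$ with irreducible $x_i\in\O(\G)$. The $x_i$ form a basis of $\O(\TT)^*/\C^*$.
So there are $N$ of them, and they are log-canonical coordinates on $\TT$ with a rational coefficient matrix $\Omega$. They are eigenfunctions of $H_T$.
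We identify $\h_T$ with a rational subspace of $\C^N$ via the eigenvalues. By assumption, this subspace and the rows of $\Omega$ span $\C^N$.

Call an index $k$ stable if the restrictions of $x_j$, $j\ne k$, to $E_k$ are algebraically independent, and mutable otherwise. Order the indices so that the mutable ones are $1,\dots,n$.

{\it The exchange matrix}. Let $k$ be mutable. The functions $x_j$, $j\ne k$, map an open part of $E_k$ to $(\C^*)^{N-1}$; the closure $Z_k$ of the image is a proper irreducible subvariety.
The derivations $x_j^{-1}\{x_j,\cdot\}$, $j\ne k$, and the elements of $\h_T$ are regular at the generic point of $E_k$ and tangent to $E_k$.
They descend to invariant vector fields on $(\C^*)^{N-1}$ tangent to $Z_k$, and these span a rational subspace of dimension at least $N-2$.
Hence $Z_k$ is a coset of a subtorus of codimension one. So $Z_k=\{x^{b_k}=c_k\}$, where $b_k$ is a primitive integer vector with $b_{kk}=0$, orthogonal to $\h_T$ and to all rows of $\Omega$ except, possibly, the $k$th one.
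By the spanning assumption, $b_k$ is not orthogonal to the $k$th row. Choose its sign so that $d_k=(b_k\Omega)_k>0$.

Let $\wB$ be the matrix with the rows $b_k$ and $B$ be its principal part. Then $\wB\Omega=(D\;0)$, where $D$ is the diagonal matrix with the entries $d_k$. So $\wB$ has full rank.
The matrix $DB^t=\wB\Omega\wB^t$ is skew-symmetric, so $B$ is skew-symmetrizable. Since $\wB$ has full rank, we can rescale the $x_i$ so that all $c_k$ equal $-1$.
We obtain a seed. The corresponding cluster structure $\CC$ satisfies $\pi\in\PP(\CC)$ and $\h_T\subset\t(\CC)$.

{\it Adjacent tori}. Write $1+x^{b_k}=x_k^pu$, where $p\ge1$ and $u$ is a unit in the local ring of $E_k$. Taking the bracket with $x_k$ we get
\[
x_k^{p-1}\{x_k,u\}=-d_kx^{b_k}.
\]
Therefore $p=1$ and $\{x_k,u\}$ does not vanish on $E_k$. The derivation $\{x_k,\cdot\}$ descends to $\C(E_k)$, where it annihilates all $x_j$, $j\ne k$, but not $u$.
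So $u$ is transcendental over these functions on $E_k$, and the same is true for $x_k'=x^{[-b_k]_+}u$.
Let $\TT_k$ be the torus of the adjacent seed. We have shown that the birational map from $\G$ to $\TT_k$ sends $E_k$ dominantly to the prime divisor $E_k'=\{x^{b_k}=-1\}\subset\TT_k$.
Hence $E_k$ and $E_k'$ have the same local ring. Moreover, $\TT_k\setminus E_k'$ is an open subset of $\TT$. By normality,
\[
\O(\G)[F_\CC^{-1}]=\O(\TT)\cap\O(\TT_1)\cap\dots\cap\O(\TT_n).
\]
Since $\wB$ has full rank, \cite[Corollary~1.9]{BFZ} says that the right hand side equals the intersection of the rings $L_\Sigma[F_\CC^{-1}]$ over all seeds.

{\it Stable variables}. Let $j$ be stable. By the definition of stable indices, the order of a Laurent polynomial in $x_1,\dots,x_N$ along $E_j$ is the lowest exponent of $x_j$ in it.
This lowest exponent is the same in all seeds. Indeed, an exchange binomial is not divisible by $x_j$, so modulo $x_j$ a mutation remains a birational change of the other variables.
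Hence an element of $\O(\G)[F_\CC^{-1}]$ is regular on $\G$ if and only if it lies in every $L_\Sigma$. So $\CC$ is admissible.
\end{proof}

\section{Proof of the main theorem}\label{SecProof}

{\it Step 1: construction of $\CC_T$}. Let $T$ be aperiodic, and choose $r$ in its class with a rational $S$.
The set $\UU$ is the right translate of the open double Bruhat cell by a representative of the longest element of the Weyl group of $\G$.
Up to a constant factor, this translation carries the standard Poisson--Lie bracket to the bracket $\pi_\st$ with $S=\frac12$.
By \cite{BFZ} and \cite[Section~5.1]{GSV}, the open double Bruhat cell contains an open torus whose coordinates, the generalized minors of an initial seed, are eigenfunctions of $\bH$ and are log-canonical with rational coefficients.
A change of $S$ adds to the bracket an element of $\Lambda^2\bh$. So $\UU$ contains an open $\bH$-stable torus $\TT_0$ that is log-canonical for our $\pi_\st$, with rational coefficients.

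By Propositions~\ref{poisson} and~\ref{span}, the bracket $\pi_r$ and the torus $\psi(\TT_0)$ satisfy the assumptions of Proposition~\ref{seed}.
Let $\CC_T$ be the resulting cluster structure and $F_T=F_{\CC_T}$. It is minimal by Theorem~\ref{toR}(ii).
By Theorem~\ref{toR}(iii) and Lemma~\ref{central}, $\t(\CC_T)\subset\h_T$, so $\t(\CC_T)=\h_T$ and $m=2\ell-|\Gamma_1|$.
The space $\PP(\CC_T)$ contains all $\pi_{ar+s}$ with $s\in\Lambda^2\h_T$. In particular, it contains the brackets of all R-matrices in the class of $T$.

\smallskip
{\it Step 2: assertion\/} (ii). Let $\CC$ be minimal, and take any nondegenerate bracket in $\PP(\CC)$.
By Theorem~\ref{toR} and Proposition~\ref{bdclass}(ii), after rescaling the bracket and translating $\CC$, it equals $\pi_r$ with $r$ in the class of some triple $T$.
By Lemma~\ref{central}, $\t(\CC)\subset\h_T$. So $\pi_r$ and $\h_T$ span, and $T$ is aperiodic by Proposition~\ref{span}.
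Consider the left hand side of \eqref{pfaff} for $\CC$. It is a product of elements of $\PP(\CC_T)$ and $\t(\CC_T)$, so by Proposition~\ref{intrinsic}(iii) it is a multiple of $F_T\vol_\G^{-1}$.
Hence $F_\CC$ is proportional to $F_T$, and (ii) is proved.

\smallskip
{\it Step 3: compatible brackets}. Let $Z\subset\DD$ be the stabilizer of the line $\C F_T$. We claim that its Lie algebra is $\h_T$. Clearly, it contains $\h_T$.
The group $Z$ permutes the critical valuations of $\CC_T$. The stabilizer in $Z$ of a critical valuation $v$ is the stabilizer of a filtration of the rational module $\O(\G)$, so it is closed.
It has countable index by Proposition~\ref{intrinsic}(i), and hence contains the identity component of $Z$.
Therefore the elements of the Lie algebra of $Z$ satisfy \eqref{log} for all critical $v$. By Proposition~\ref{intrinsic}(ii) they lie in $\t(\CC_T)=\h_T$, as claimed.

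By Step 2, every nondegenerate element of $\PP(\CC_T)$ is given by $a\Ad_gr'$, where $r'$ lies in the class of an aperiodic triple $T'$ and $g\cdot F_{T'}\in\C F_T$.
In this situation $\Ad_g\h_{T'}=\h_T$ by Proposition~\ref{intrinsic}(ii), so the identity component of $Z$ fixes $\Ad_gr'$.
There are finitely many triples $T'$, for each of them the possible elements $g$ form at most one coset of $Z$, and $Z$ has finitely many components.
Therefore the nondegenerate elements are covered by finitely many subspaces of dimension $1+\dim\Lambda^2\h_T$.
They are dense in $\PP(\CC_T)$, so this number bounds $\dim\PP(\CC_T)$. Together with Step 1, this completes the proof of (i).

\smallskip
{\it Step 4: assertion\/} (iii). Let $r$ and $r'$ be in the classes of $T$ and $T'$. Suppose that $g\cdot\CC_{T'}$ is equivalent to $\CC_T$.
By (i) and Proposition~\ref{intrinsic}(ii), $\Ad_gr'=ar+s$ with $s\in\Lambda^2\h_T$. Since $\h_T$ is abelian and commutes with $r$, the Schouten square of $ar+s$ is $a^2\chi$. So $a=\pm1$.
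Thus $r'$ or $-r'$ is conjugate to an element of the class of $T$, and $T'\in\{T,T^\dagger\}$ by Lemma~\ref{central}.

Conversely, by the same lemma, the bracket $\pi_{-r}\in\PP(\CC_T)$ is a translate of a bracket from the class of $T^\dagger$. It is nondegenerate, so Step 2 shows that $\CC_T$ is equivalent to a translate of $\CC_{T^\dagger}$.
The proof of Theorem~\ref{main} is complete. \qed

\begin{remark}
Section~6 of \cite{GSV} gives a triangular Poisson--Lie structure on $SL_2$ that is not compatible with any cluster structure. Theorem~\ref{main} gives a general statement of this kind in rank at least two:
if $[r,r]=0$ and $\pi_r$ is compatible with a minimal cluster structure, then $r$ lies in the exterior square of a Cartan subalgebra of $\dd$.
\end{remark}

\section{The case of $SL_3$}\label{SecEx}

For $\alpha\in\Pi$ denote by $\bar\alpha$ the other simple root in the same copy of $A_2$. If $\Gamma_1$ contains a whole copy, then either $\gamma$ or $\iota\gamma$ permutes it.
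So an aperiodic triple has at most one root of $\Gamma_1$ in each copy, and we get the following list.
\[
\begin{array}{c|c|c|c}
\gamma&\text{triples}&\text{classes}&\text{stable variables}\\ \hline
\varnothing&1&1&4\\
\alpha\mapsto\bar\alpha&4&4&3\\
\alpha\mapsto\bar\alpha,\ \ \iota\alpha\mapsto\iota\bar\alpha&2&2&2\\
\alpha\mapsto\iota\bar\alpha&4&2&3\\
\alpha\mapsto\iota\bar\alpha,\ \ \iota\alpha\mapsto\bar\alpha&2&2&2
\end{array}
\]
The involution $\dagger$ has two orbits on the fourth family and fixes all other triples. Hence, up to equivalence and translations, $SL_3$ carries exactly eleven minimal cluster structures.
The first row is the standard structure, and the third one contains the Cremmer--Gervais structure. The four classes in the last two rows are mixed.

Let us find the stable variables for the triple in the last row with $\alpha=\alpha_2$. Write $U=(u_{ij})$, $U^{-1}=(\hat u_{ij})$, and similarly for $X=\psi(U)$.
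The set $\UU$ is given by $u_{11}u_{33}\hat u_{11}\hat u_{33}\ne0$, and
\[
X=(1+\hat aE_{12})\,U\,(1-aE_{12}),\qquad a=\frac{u_{23}}{u_{33}},\quad \hat a=\frac{\hat u_{23}}{\hat u_{33}} .
\]
The functions $u_{23}$, $u_{33}$, $\hat u_{23}$, $\hat u_{33}$ do not change under the two elementary operations involved. So they coincide with the corresponding entries of $X$ and $X^{-1}$, and $\psi$ preserves $\vol_\G$.
Further, $u_{11}=x_{11}-\hat ax_{21}$ and $\hat u_{11}=\hat x_{11}-a\hat x_{21}$. By Proposition~\ref{intrinsic}(i), $F_T\circ\psi$ is proportional to $u_{11}u_{33}\hat u_{11}\hat u_{33}$. Therefore the two stable variables are
\[
x_{11}\hat x_{33}-x_{21}\hat x_{23},\qquad x_{33}\hat x_{11}-x_{23}\hat x_{21}.
\]
Each of them has degree at most $\omega_1+\omega_2$. By Theorem~\ref{main}(iii), this structure is not equivalent to a translate of any structure given by a pair of Belavin--Drinfeld triples for $\mathfrak{sl}_3$.

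\end{document}
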